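\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{theorem}{Theorem}
\newtheorem*{cdt}{Theorem}
\theoremstyle{definition}
\newtheorem{conj}{Conjecture}[section]

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\Qb{\overline{\Q}}
\def\G{\Gamma}
\def\SL{SL_2(\Z)}
\def\cA{{\mathcal A}}
\def\cC{{\mathcal C}}
\def\cM{{\mathcal M}}
\def\cO{{\mathcal O}}
\def\cY{{\mathcal Y}}
\def\bl{{\boldsymbol\ell}}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\Res}{Res}

\title[Denominators of individual Fourier coefficients]{Denominators of individual Fourier coefficients of noncongruence modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a modular form $\sum a(n)q^{n/\mu}$ with algebraic coefficients for a finite index subgroup of $\SL$, we show that the denominator of $a(n)$ is $D^ne^{o(n)}$ for all $n$ outside a set with $O(x^{1-\delta})$ elements up to $x$, for some $\delta>0$. Here $D$ depends only on the class of $n$ modulo an explicit integer, and $D=1$ exactly when the subseries on that class is a congruence form. This yields an unbounded denominators theorem for the coefficients of prime index. For noncongruence forms with rational coefficients we also bound the rate of growth from below by a constant over the index of the group, which is best possible.
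\end{abstract}

\maketitle

\section{Introduction}

Let $\G\subset\SL$ have finite index and let $k$ be an integer. By a modular form of weight $k$ for $\G$ we mean a holomorphic function $f$ on the upper half plane which is invariant under the weight $k$ action of $\G$ and meromorphic at the cusps. Put $u(b)=\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$ and fix $\mu\ge1$ with $u(\mu)\in\G$, so that
$$f(z)=\sum_{n\gg-\infty}a(n)q^{n/\mu},\qquad q=e^{2\pi iz}.$$
We assume throughout that the $a(n)$ are algebraic. We write $\den\alpha$ for the least positive integer whose product with $\alpha$ is an algebraic integer.

Congruence forms have bounded denominators \cite[Theorem 3.52]{Shi}. The converse is a problem going back to Atkin and Swinnerton-Dyer \cite{ASD}. Li and Long \cite{LL} proved it for forms with rational coefficients in a one-dimensional space $S_k(\G)$, $k\ge2$, when the modular curve and its cusp $\infty$ are defined over $\Q$. It is now known in general.

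\begin{cdt}[Calegari, Dimitrov and Tang {\cite[Theorem 1.0.1, \S6.3]{CDT}}]
A modular form with algebraic coefficients and bounded denominators is a congruence form.
\end{cdt}

Guo \cite{Guo} made this quantitative. For $f$ with rational coefficients put
$$\rho(f)=\limsup_{X\to\infty}\frac1X\log\lcm\{\den a(n): n/\mu\le X\}.$$
Guo's theorem is that $\rho(f)\gg_\varepsilon N_\G^{-2-\varepsilon}$ for noncongruence $f$, where $N_\G$ is the least common multiple of the cusp widths of $\G$.

Both results concern the common denominator of all the coefficients. They do not say which coefficients are responsible for it. For instance, they leave open whether the $a(\ell)$ with $\ell$ prime can all be integers for a nontrivial reason. Some residue classes must be set aside, as one sees by adding a congruence form to $f(2z)$. Let $\G^\circ$ be the largest normal subgroup of $\SL$ contained in $\G$, let $N$ be the level of the smallest congruence subgroup containing $\G^\circ$, and put
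$$M=\mu N.$$
The natural statement about individual coefficients is the following.

\begin{conj}\label{conj}
For each class $r$ modulo $M$, either $\sum_{n\equiv r}a(n)q^{n/\mu}$ is a congruence form (possibly zero), or $\den a(n)$ grows exponentially as $n\to\infty$ in that class.
\end{conj}

We prove this, with the exact rate of growth, outside an exceptional set whose size saves a power, even in short intervals. We do not prove that the exceptional set is finite.

\begin{theorem}\label{thm:main}
There are constants $C>0$ and $0<\delta<1$ depending on $f$, and numbers $D_r\ge1$ for $r\in\Z/M\Z$, each a finite product of rational powers of primes, with the following properties.
\begin{itemize}
\item[(a)] $D_r=1$ if and only if $\sum_{n\equiv r}a(n)q^{n/\mu}$ is a congruence form.
\item[(b)] $\den a(n)\le CD_n^{\,n}$ for all $n\ge1$.
\item[(c)] For $x\ge2$, any $H$ consecutive integers in $[1,x]$ include at most $CH^{1-\delta}\log x$ integers $n$ with $\den a(n)<D_n^{\,n}e^{-H}$.
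\end{itemize}
\end{theorem}

Taking $H$ of size $\sqrt x$, we see that $\den a(n)=D_n^{\,n}e^{O(\sqrt n)}$ outside a set with $O(x^{1-\delta/3})$ elements up to $x$. Taking $H$ of size $(\log x)^{3/\delta}$, we get $O(x/\log^2x)$ exceptions, which is negligible compared with the number of primes. With the prime number theorem for progressions this gives the following.

\begin{cor}
For all primes $\ell$ outside a set of relative density zero,
$$\log\den a(\ell)=\ell\log D_\ell+O\big((\log\ell)^{3/\delta}\big).$$
In particular, if the $a(\ell)$ with $\ell$ prime have bounded denominators, or only denominators $e^{o(\ell)}$, then $\sum_{(n,M)=1}a(n)q^{n/\mu}$ is a congruence form.
\end{cor}

Our second theorem bounds the rate from below.

\begin{theorem}\label{thm:rate}
Suppose that $f$ has rational coefficients and is not a congruence form. Then
$$\rho(f)\ge\frac{\log2}{9\,[\SL:\G]}\qquad\text{and}\qquad\rho(f)\gg\frac1{N_\G^2\log 2N_\G},$$
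with an absolute implied constant.
\end{theorem}

The first bound is optimal up to the constant: replacing $f(z)$ by $f(\ell z)$ for a prime $\ell$ divides $\rho$ by $\ell$ and multiplies the index by at most $\ell+1$. The second sharpens Guo's theorem. Guo's question whether $\rho(f)\gg1/N_\G$ is not settled here.

The theorem of Calegari, Dimitrov and Tang is an input to our proofs, where it supplies a prime at which the radius of convergence is less than $1$. The second bound in Theorem \ref{thm:rate} also uses Guo's holonomy bound. Theorem \ref{thm:main} is related to the theorem of B\'ezivin \cite{Bez} and Methfessel \cite{Met} that the zeros of a sequence satisfying a linear recurrence with polynomial coefficients form finitely many progressions and a set of density zero. As they do, we look for additive patterns in the exceptional set, in our case Hilbert cubes, found as in Szemer\'edi's cube lemma \cite{Sze}. The coefficients of a nonconstant modular form satisfy no such recurrence. We obtain $p$-adic substitutes by reducing differentials on an auxiliary curve, with a logarithmic loss of precision as in Kedlaya's algorithm \cite{Ked}.

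\section{Representations and $p$-adic radii attached to $f$}

Let $\cM_k$ be the space of weight $k$ forms with algebraic coefficients for all finite index subgroups. A weight $k$ form $g$ lies in $\cM_k$ exactly when $g/\eta^{2k}$ is integral over $\Qb[j]$. Hence $SL_2(\Q)$ acts on $\cM_k$. Also, if $g\in\cM_k$ is a series in a root $t$ of $q$, then for large $c$ the power series $t^cg$ is integral over $\Qb\otimes\Z[[t]]$. By Eisenstein's theorem (see \cite{BB}), applied to expansions in $1/j$, the coefficients of $t^cg$ lie in a number field, and for some integer $B$ the $n$th one has denominator dividing $B^{n+1}$ and conjugates of size at most $B^{n+1}$.

Given an embedding $\Qb\subset\C_p$, with valuation normalized by $v(p)=1$, define for $g=\sum c_\nu q^\nu\in\cM_k$
$$\lambda(g)=\max\Big(0,\ \limsup_{\nu\to\infty}\frac{-v(c_\nu)}{\nu}\Big)<\infty.$$
We use freely the structure of $p$-adic analytic curves given by semistable reduction \cite{BPR}.

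\begin{lemma}\label{lem:radius}
Let $g=\sum c_\nu q^\nu\in\cM_k$.
\begin{itemize}
\item[(a)] $v(c_\nu)\ge-\lambda(g)\nu-O(1)$.
\item[(b)] If $\lambda'\ge0$ and $g$ is a quotient of two series converging for $0<|q|<p^{-\lambda'}$, then $\lambda(g)\le\lambda'$.
\item[(c)] $\lambda(g)$ is rational.
\end{itemize}
\end{lemma}

\begin{proof}
The Gauss norms on the discs $|q|\le p^{-\lambda'}$, $\lambda'>\lambda(g)$, are multiplicative. So the monic equation of $t^cg$ bounds these norms of $t^cg$ uniformly, which is (a). Part (b) holds because the ring of analytic functions on a closed disc is integrally closed.

The series $t^cg$ defines a section, over its open disc of convergence, of a smooth finite cover of the disc $|t|<1$. Suppose $\lambda(g)$ is irrational. Then over a thin annulus about the radius of convergence the cover is a disjoint union of annuli. The one that meets the section has degree one, so the section extends to a larger disc. This is absurd.
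\end{proof}

Let $\cC$ be the congruence kernel, that is, the kernel of the map from the profinite completion of $\SL$ to $SL_2(\widehat\Z)$ (see \cite{Ser}). It acts on $\cM_k$ with finite orbits, and its invariants are the congruence forms. Conjugation by an element of $SL_2(\Q)$ is an isomorphism between two congruence subgroups which respects both the profinite and the congruence topology. So the action of $SL_2(\Q)$ normalizes that of $\cC$, and $SL_2(\Q)$ permutes the irreducible representations of $\cC$ with finite image.

Let $\mathcal T$ be the set of nontrivial irreducible constituents of the representation of $\cC$ generated by $f$. They factor through the image $\G(N)\G^\circ/\G^\circ$ of $\cC$ in $\SL/\G^\circ$. As $\G(N)$ acts on this image by inner automorphisms, it fixes every member of $\mathcal T$.

\begin{lemma}\label{lem:disjoint}
If $b\in\Q$ and $u(b)$ carries a member of $\mathcal T$ to a member $\tau$ of $\mathcal T$, then $Nb\in\Z$.
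\end{lemma}

\begin{proof}
Let $S\subset SL_2(\Q)$ be the stabilizer of $\tau$. Dividing by $\eta^{2k}$, we find a nonzero $\tau$-isotypic $g\in\cM_0$. It is not congruence, so by \cite{CDT} and Lemma \ref{lem:radius}(a) we can choose an embedding with $\lambda(g)>0$. By Galois theory, every $\tau$-isotypic element of $\cM_0$ lies in the field generated by the congruence functions and the finite orbit $\cC g$. By Lemma \ref{lem:radius}(b), $\lambda$ is bounded on these elements. If $\gamma\in S$ is upper triangular with first entry $\alpha$, then $g|\gamma^i$ is $\tau$-isotypic and $\lambda(g|\gamma^i)=\alpha^{-2i}\lambda(g)$ for all $i\in\Z$. Hence $\alpha=\pm1$.

Thus the $S$-orbit of the first basis vector of $\Q^2$ meets each line in at most two points. Since $S\supset\G(N)$ and $\G(N)$ has finitely many orbits on lines, this orbit has bounded denominators. It spans an $S$-stable lattice, so the elements of $S$ have integral traces. Now $S$ contains $\left(\begin{smallmatrix}1&0\\N&1\end{smallmatrix}\right)$ and its conjugate by $u(b)$. Their product has trace $2-N^2b^2$.
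\end{proof}

Subtract from $f$ the average of its $\cC$-orbit, which is a congruence form for $\G$. What remains is the primitive part $f'=\sum a'(n)q^{n/\mu}$ in the sense of \cite{LL}. Put
\begin{equation}\label{eq:fr}
f_r=\sum_{n\equiv r\ (M)}a'(n)q^{n/\mu}=\frac1M\sum_{i=0}^{M-1}\zeta_M^{-ir}\,f'|u(i/N),
\end{equation}
where $\zeta_M=e^{2\pi\sqrt{-1}/M}$. The representation generated by $f_r$ has no trivial constituent, so $f_r$ is a congruence form only if it is zero. Theorem \ref{thm:main} will follow from a statement about one place.

\begin{theorem}\label{thm:local}
Fix $r$ and an embedding $\Qb\subset\C_p$ such that $\lambda:=\lambda(f_r)/\mu>0$. There is $\delta>0$ such that any $H$ consecutive integers in $[1,x]$, $x\ge2$, include $O(H^{1-\delta}\log x)$ integers $n\equiv r\pmod M$ with $v(a'(n))\ge-\lambda n+\sqrt H$.
\end{theorem}

To deduce Theorem \ref{thm:main}, let $\lambda_{p,r}$ be the largest value of $\lambda(f_r)/\mu$ over the embeddings into $\C_p$, and put $D_r=\prod_pp^{\lambda_{p,r}}$. Only finitely many primes divide the denominators, and the $a(n)-a'(n)$ have bounded denominators. So Lemma \ref{lem:radius} gives (b) and the shape of $D_r$. By \cite{CDT}, $D_r=1$ if and only if $f_r=0$, which is (a). Outside finitely many exceptional sets from Theorem \ref{thm:local} we have $\den a(n)\ge D_n^{\,n}e^{-O(\sqrt H)}$. This gives (c) for large $H$, and (c) is trivial for bounded $H$.

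\section{Comparing nearby Fourier coefficients}

Until the end of \S5 we work in the setting of Theorem \ref{thm:local}, and constants may depend on $f$, $r$ and the embedding. Let $K$ be a finite extension of $\Q_p$, enlarged when necessary, with integers $\cO$ and residue field $\F$. Since $\lambda$ is rational, we may write $t=q^{1/\mu}=\kappa T$ with $\kappa\in K$ and $v(\kappa)=\lambda$. By Lemma \ref{lem:radius}(a), a nonzero constant multiple of $t^cf_r$ has the form
$$F=\sum_{n\ge0}c(n)T^n\in\cO[[T]].$$
It has radius of convergence exactly $1$ and is supported on one class modulo $M$.

Put $\sigma=\lambda/2$. Let $\cA$ be the ring of series over $\C_p$ converging on $|T|\le p^\sigma$, with the valuation $v_\sigma(\sum b_iT^i)=\min_i(v(b_i)-\sigma i)$. Note that $v_\sigma(t)=\sigma$. The series $F$ is integral over $\cA_K=\cA\cap K[[T]]$.

\begin{lemma}\label{lem:model}
The $c(n)$ do not tend to $0$. Moreover, there are a smooth projective curve $\cY$ over $\cO$ with geometrically connected fibres, a section $O$, a sum $\Sigma$ of sections disjoint from each other and from $O$, and a function on $\cY$, also denoted $T$, with divisor $O+\sum_{P\in\Sigma}e_PP$, $e_P\in\Z$, such that the following holds. For every integer $J\ge1$, the series $F$ is congruent modulo $p^J$ to the expansion at $O$ of some $F_J\in H^0(\cY,\cO_\cY(CJ\Sigma))$, with $C$ independent of $J$.
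\end{lemma}

\begin{proof}
Let $\mathcal E$ be the fraction field of the $p$-adic completion of $\cO((T))$. It is a complete discretely valued field with residue field $\F((T))$. Let $E\subset\mathcal E$ be the closure of $K(T)$. Let $E^\dagger\subset E$ be the field of germs of analytic functions at the Gauss point, that is, of functions analytic on a region $|T|\le1+\epsilon$, $|B(T)|\ge1-\epsilon$ with $B\in\cO[T]$ monic and $\epsilon>0$. The field $E^\dagger$ is henselian \cite[\S\S2.3--2.4]{Ber}. So it and each of its finite extensions is algebraically closed in its completion. As $\cA_K\subset E^\dagger$, the series $F$ is algebraic over $E^\dagger$. If $c(n)\to0$, then $F\in E$, hence $F\in E^\dagger$, and $F$ converges beyond radius $1$. This proves the first assertion.

The finite extension $E(F)/E$ has ramification index one. Its residue field lies in $\F((T))$, so it is separable over $\F(T)$. This residue field is the function field of a smooth projective curve $\overline Y$ with a rational point $O$ at which $T$ is a uniformizer.

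We lift $T:\overline Y\to\mathbb P^1$ by formal patching. We may assume that all points above $0$, $\infty$ and the branch points are rational. Away from these points the cover is \'etale and lifts uniquely. At each of them, a local coordinate on $\mathbb P^1$ (we take $T$ at $0$ and $1/T$ at $\infty$) is a power of a uniformizer $z$ times a unit of $\F[[z]]$. Lift this unit to $\cO[[z]]$. On the punctured formal neighbourhoods both lifts are \'etale, hence canonically isomorphic. They glue modulo each power of $p$ by \cite{BL}, and Grothendieck's existence theorem gives a finite flat map $T:\cY\to\mathbb P^1_\cO$ with special fibre $\overline Y$. The curve $\cY$ is smooth, and the divisor of $T$ is supported on disjoint sections. Let $\Sigma$ consist for now of those other than $O$.

Expansion at $O$ embeds $K(\cY)$ in $\mathcal E$. Its closure is unramified over $E$ with the same residue field as $E(F)$, so it equals $E(F)$ by Hensel's lemma. Therefore $F\in E^\dagger K(\cY)$. This means that $F$ is analytic on the complement of finitely many residue discs of $\cY$ and on a boundary annulus of each of them. It extends over the residue disc of $O$, since its expansion there has no negative powers. Add to $\Sigma$ a section, with $e_P=0$, in each of the other discs that does not yet contain one. Then $F$ is overconvergent on the affine curve $\cY\smallsetminus\Sigma$. In terms of generators $x_1,\dots,x_m$ of its coordinate ring, $F=\sum_Ib_Ix^I$ with $v(b_I)\ge\epsilon|I|-O(1)$ for some $\epsilon>0$. Truncation at $|I|=O(J)$ gives $F_J$. It is integral because its expansion is integral and $\overline Y$ is irreducible.
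\end{proof}

The next lemma replaces a recurrence. It expresses all the $c(n-h)$, to high precision, through a bounded number of quantities depending only on $n$. The valuation of a vector is the least valuation of its entries.

\begin{lemma}\label{lem:red}
There are constants $R,C$, vectors $\mathbf x(n)\in\cO^R$, and for $J\ge1$ and $0\le h\le J$ vectors $\bl_{h,J}(s)\in K(s)^R$ with entries of degree at most $CJ$, such that for all integers $n>CJ$:
\begin{itemize}
\item[(a)] $v(\bl_{h,J}(n))\ge-\log_p(Cn)$;
\item[(b)] $v\big(c(n-h)-\bl_{h,J}(n)\cdot\mathbf x(n)\big)\ge J$;
\item[(c)] $v\big(\bl_{h,J}(n)-\bl_{h,J'}(n)\big)\ge J'-\log_p(Cn)$ if $\max(h,1)\le J'\le J$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Omega_j=H^0(\cY,\Omega^1(O+(j+1)\Sigma))$. For $\omega\in\Omega_j$ let $[\omega]_n\in\cO$ be the coefficient of $T^n\,dT/T$ at $O$. Fix $j_0\ge1$ with $H^1(\cY,\cO_\cY(j_0\Sigma))=0$ and a basis $\omega_1,\dots,\omega_R$ of $\Omega_{j_0}$. Put $\mathbf x(n)=([\omega_1]_n,\dots,[\omega_R]_n)$.

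At $P\in\Sigma$ choose a formal parameter $z$, and write $T$ as a constant times $z^{e_P}\psi$ with $\psi\in1+z\cO[[z]]$. For $i>j_0$ choose a function $\varphi_{P,i}$, regular on $\cY\smallsetminus\Sigma$, whose only polar term of order greater than $j_0$ along $\Sigma$ is $z^{-i}$ at $P$. Put $\nabla g=dg-sg\,dT/T$, so that
$$\nabla(\psi^sz^{-i})=-(e_Ps+i)\,\psi^sz^{-i}\,dz/z.$$
The coefficient of $z^i$ in $\psi^{\pm s}$ is a polynomial in $s$ of degree at most $i$ mapping $\Z$ to $\cO$.

Given $\omega\in\Omega_j$ with $j\ge j_0$, expand $\psi^{-s}\omega=\sum_{i\le j}\beta_i(s)z^{-i}dz/z$ at $P$, and put
$$g_P=-\sum_{j_0<i\le j}\frac{\beta_i(s)}{e_Ps+i}\,\psi^sz^{-i}.$$
Let $g$ be the $K(s)$-linear combination of the $\varphi_{P,i}$ which has, at every $P$, the same polar terms of order greater than $j_0$ as $g_P$. Then $\omega-\nabla g\in\Omega_{j_0}\otimes K(s)$. Let $\bl(\omega)\in K(s)^R$ be its coordinate vector. It is linear in $\omega$ and independent of $j$.

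The coefficients of $g$ are sums of terms $\gamma(s)/(e_Ps+i)$, where $0<i\le j$ and $\gamma$ is a polynomial of degree at most $j$ mapping $\Z$ to $\cO$. So $\bl(\omega)$ has degree $O(j)$. For an integer $n>j$ the numbers $e_Pn+i$ are nonzero integers of size $O(n)$. Since $\Omega_{j_0}$ is saturated in $\Omega_j$, it follows that $v(\bl(\omega)(n))\ge-\log_p(Cn)$. Finally $[\nabla g]_n=0$ when $s=n$, so
$$[\omega]_n=\bl(\omega)(n)\cdot\mathbf x(n).$$

Now take $\bl_{h,J}=\bl(T^hF_J\,dT/T)$, for which $j=O(J)$. This gives (a) and (b). Part (c) follows from $T^h(F_J-F_{J'})\,dT/T\in p^{J'}\Omega_j$.
\end{proof}

\section{Fourier coefficients in arithmetic progressions}

For a power series $G=\sum g_iT^i$ over $\C_p$ put
$$w_n(G)=\min_{i\le n}\big(v(g_i)+\sigma(n-i)\big).$$
For integral $G$ this is large exactly when a long run of coefficients ending at $n$ is $p$-adically small. With $\partial=d/dT$, $\theta=T\partial$ and $B\in\cA$, we have
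\begin{equation}\label{eq:w}
\begin{aligned}
w_n(BG)&\ge v_\sigma(B)+w_n(G),&\qquad w_n(TG)&=w_{n-1}(G),\\
w_n(\theta G)&\ge w_n(G),& w_{n-1}(\partial G)&\ge w_n(G).
\end{aligned}
\end{equation}

Let $Z$ be the normalization of the disc $|T|\le p^\sigma$ in the splitting field of $F$. We may assume it is geometrically connected. Modular curves are unramified over $0<|1/j|<1$, so $Z$ is unramified outside $T=0$. Hence $\theta$ preserves the ring of functions on $Z$, which is a finite $\cA_K$-module. As $\cA_K$ is noetherian, there is an equation
\begin{equation}\label{eq:ode}
\theta^bF=\sum_{i<b}B_i\,\theta^iF,\qquad B_i\in\cA.
\end{equation}

\begin{lemma}\label{lem:gap}
For all large $n$ we have $w_n(F)\le C\log n$.
\end{lemma}

\begin{proof}
Suppose that $w_n(F)/\log n\to\infty$ along a sequence of $n$. Let $U_n=\sum_{i\le n}c(i)T^i$. Let $Y_1,\dots,Y_m$ be a basis of the $K$-span of the conjugates of $F$ on $Z$. This span is Galois stable, so it is the solution space of an operator $\mathcal L\in\cA_K[\theta]$ of order $m$. Since $\mathcal LF=0$, the series $\mathcal LU_n$ has no terms of degree at most $n$. Also $v_\sigma(\mathcal LU_n)\ge w_n(F)-\sigma n-O(1)$. Hence all its coefficients have valuation at least $w_n(F)-O(1)$.

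All but finitely many branches at a point of $Z$ above the Gauss point are open discs mapping finitely onto residue discs in $|T|=1$. Choose one on which the Wronskian of the $Y_l$ and the leading coefficient of $\mathcal L$ do not vanish, and let $\xi$ be a coordinate identifying it with $|\xi|<1$. Then $T$ becomes an element of $\cO[[\xi]]$ with nonconstant reduction $\overline T$. The functions on $Z$ become series with bounded coefficients, and so do the inverses of those without zeros on the disc.

Define $\gamma_l\in K[[\xi]]$ by $\theta^iU_n=\sum_l\gamma_l\theta^iY_l$ for $0\le i<m$. The $\gamma_l$ are bounded uniformly in $n$. By variation of constants, $d\gamma_l/d\xi$ is a fixed bounded series times $\mathcal LU_n$. So the coefficients of $\xi,\dots,\xi^{n^2}$ in $\gamma_l$ have valuation at least $w_n(F)-2\log_pn-O(1)$, which tends to infinity. Pass to a subsequence on which the $\gamma_l(0)$ converge. We obtain a $K$-linear combination $Y$ of the $Y_l$ such that the coefficients of $1,\xi,\dots,\xi^{n^2}$ in $U_n-Y$ tend to $0$ uniformly.

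By Lemma \ref{lem:model}, $\liminf v(c(n))$ is finite, so it equals $v(\varpi)$ for some $\varpi\in\cO$. Choose $n_0$ with $v(c(n))\ge v(\varpi)$ for $n>n_0$. Then $(U_n-U_{n_0})/\varpi$ reduces to a polynomial $V_n\in\F[T]$, whose degree is at most $n$ and tends to infinity. The series $(Y-U_{n_0})/\varpi$ is integral, and its reduction $V\in\F[[\xi]]$ satisfies $V\equiv V_n(\overline T)\pmod{\xi^{n^2}}$ for large $n$ in our sequence. Reducing an algebraic equation over $\cA_K$, we find a nonzero polynomial $\Phi$ over $\F$ with $\Phi(\overline T,V)=0$. The polynomial $\Phi(T,V_n(T))$ has degree $O(n)$ and vanishes at $\overline T(0)$ to order $\gg n^2$, so it is zero for large $n$. Thus $\Phi(T,\cdot)$ has infinitely many roots, a contradiction.
\end{proof}

We now pass to progressions, with a loss that is polynomial in the modulus. In the next two lemmas $h\ge2$ is a multiple of $M$, and $G$ is the subseries of $F$ on any class modulo $h$ inside the class modulo $M$ that supports $F$. The constants do not depend on $h$ or $G$.

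\begin{lemma}\label{lem:proj}
There is an identity $QF=\sum_iQ_i\,\theta^iG$, with finitely many terms, in which $Q$ and the $Q_i$ are power series in $t$ with integral coefficients in $\C_p$, and $v_\sigma(Q)\le h^{O(1)}$.
\end{lemma}

\begin{proof}
Let $W$ be the span of the orbit $\cC f_r$. It is stable under $u(\mu)$ and under some $\G(N_1)$. Together these act on $W$ through a finite group, say of order $e$. Put $W_i=W|u(i\mu/h)$ for $0\le i<h/M$. By \eqref{eq:fr}, the constituents of $W$ are transforms of members of $\mathcal T$ by $u(\frac1N\Z)$. Since $0\le i\mu/h<1/N$, Lemma \ref{lem:disjoint} shows that no two of the $W_i$ share a constituent. So their sum is direct. Let $\pi$ be the projection of the sum onto $W_0$. The subseries $g$ of $f_r$ on a class $n_0\equiv r\pmod M$ modulo $h$ satisfies
$$g=\frac Mh\sum_{0\le i<h/M}\zeta_h^{-in_0}\,f_r|u(i\mu/h),\qquad \pi g=\frac Mhf_r.$$

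Let $g_1,\dots,g_m$, with $m=O(h)$, be the basis of $\bigoplus W_i$ formed by the translates of a fixed basis of $W$. Let $\vartheta$ be the Serre derivative, equal to $q\,d/dq-kE_2/12$ in weight $k$. Let $\mathcal W=\det(\vartheta^ig_l)_{0\le i<m,\,1\le l\le m}\ne0$, and let $\mathcal W_i$ be obtained by replacing row $i$ by $(\pi g_l)$. Cramer's rule gives
\begin{equation}\label{eq:cramer}
\mathcal W\,\pi g=\sum_{i<m}\mathcal W_i\,\vartheta^ig.
\end{equation}

The group $\G(N_1h^2)$ and the matrix $u(\mu)$ preserve each $W_i$. They therefore commute with $\pi$ and multiply $\mathcal W$ and all $\mathcal W_i$ by the same $e$th roots of unity. The $g_l$ have poles of order $O(h^2)$ in $q$ at every cusp. Multiply \eqref{eq:cramer} by $\mathcal W^{e-1}\Delta^{Ch^3}$, where $\Delta=\eta^{24}$ and $C$ is a large integer. Its coefficients become holomorphic modular forms $Q^*\ne0$ and $Q_i^*$ for $\G(N_1h^2)$, of weight $h^{O(1)}$, which are series in $t$.

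By Sturm's theorem \cite{Stu}, the least valuation of the coefficients of a holomorphic form of weight $w$ for a congruence subgroup of index $\iota$ is attained at an exponent $\nu\le w\iota/12$. Here this bound is $h^{O(1)}$. By the Eisenstein bounds of \S2, the coefficients of $Q^*$ and $Q^*_i$ in this range have denominators and conjugates at most $\exp(h^{O(1)})$. They lie in a number field of degree $O(h)$. Taking norms, we see that the nonzero ones satisfy $|v(\cdot)|\le h^{O(1)}$. So all coefficients of $Q^*$ and the $Q_i^*$ have valuation at least $-h^{O(1)}$, and $v_\sigma(Q^*)\le h^{O(1)}$. It remains to multiply by $t^c$, to write the $\vartheta^i$ in terms of $\theta$, and to clear denominators by a factor $p^{h^{O(1)}}$.
\end{proof}

\begin{lemma}\label{lem:prog}
There is a constant $A\ge1$ such that $w_n(G)\le h^A+A\log n$ whenever $n\ge h^A$.
\end{lemma}

\begin{proof}
We use \eqref{eq:w} repeatedly. Lemma \ref{lem:proj} gives $w_n(QF)\ge w_n(G)$. From
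$$Q^{i+2}\theta^{i+1}F=Q\,\theta(Q^{i+1}\theta^iF)-(i+1)(\theta Q)\,Q^{i+1}\theta^iF$$
we get $w_n(Q^b\theta^iF)\ge w_n(G)$ for $i<b$. Iterating \eqref{eq:ode}, we get $w_n(Q^b\theta^iF)\ge w_n(G)-Ci$ for all $i$.

By Weierstrass preparation, $Q^b$ times a unit of $\cA$ is a monic polynomial $S(T)$, of degree $\beta$ say, with $v_\sigma(S)=-\sigma\beta$. As $Q$ has integral coefficients in $t$, we have $\sigma\beta\le v_\sigma(Q^b)\le h^{O(1)}$, and the unit has $v_\sigma\ge-h^{O(1)}$. Since $T^i\partial^i=\theta(\theta-1)\cdots(\theta-i+1)$, it follows that
$$w_{n-i}(S\,\partial^iF)\ge w_n(G)-h^{O(1)}\qquad(0\le i\le\beta).$$
Taking the commutator of $S$ with $\partial$ a total of $\beta$ times gives
$$\beta!\,F=\sum_{i=0}^\beta(-1)^i\binom\beta i\partial^{\beta-i}(S\,\partial^iF).$$
Hence $w_{n-\beta}(F)\ge w_n(G)-h^{O(1)}$. Now apply Lemma \ref{lem:gap}.
\end{proof}

\section{Proof of Theorem \ref{thm:local}}

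Let $I$ be a set of $H$ consecutive integers in $[1,x]$. Let $E$ be the set of $n\in I$ in the class supporting $F$ for which $v(c(n))\ge H^{1/3}$. Passing from $f_r$ to $F$ shifts the indices and the normalized valuations by constants, so it suffices to prove $|E|=O(H^{1-\delta}\log x)$. Put $y=H^\delta$. We may assume that $H$ is large and that $\log x\le y$. We suppose that $|E|\ge H/y$ and derive a contradiction to Lemma \ref{lem:prog}.

With $R$ and $A$ as in Lemmas \ref{lem:red} and \ref{lem:prog}, put
$$a=2^{R+2},\qquad L=\lceil y^{(2a+2)A+2}\rceil,\qquad J_\nu=(10L)^{\nu+1}\quad(0\le\nu\le R(R+2)+1),$$
and $J^*=2\max J_\nu$. Let $p^e$ and $p^{e'}$ be the least powers of $p$ exceeding $y^{a+1}$ and $LJ^*y^{a+1}$ respectively. All these numbers are bounded by a power of $y$ whose exponent depends only on $R$ and $A$. We fix $\delta$ so small that $p^{e'}\le H^{1/3}$ for large $H$.

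\medskip\noindent\emph{Step 1: a cube that occurs many times.}
Let $E'\subset I$ have at least $\alpha H$ elements, where $y^{-a}\le\alpha\le1$. Cut $I$ into at most $\alpha H/2$ progressions of difference $Mp^e$ and length at most $\lceil4/\alpha\rceil$. At least $\alpha H/2$ elements of $E'$ have a predecessor from $E'$ in their progression. So some positive multiple $h\le y^{2a+2}$ of $Mp^e$ satisfies $|E'\cap(E'+h)|\ge\alpha^2H/10$.

Apply this $R+1$ times, starting from $E$. After $i$ steps the density is at least $10(10y)^{-2^i}\ge y^{-a}$. We obtain positive multiples $h_1,\dots,h_{R+1}\le y^{2a+2}$ of $Mp^e$. Put $S_0=\{0\}$ and $S_i=S_{i-1}\cup(S_{i-1}+h_i)$. Then
$$E^*=\{n:n-S_{R+1}\subset E\}$$
has at least $Hy^{-a}$ elements. All elements of $S_{R+1}$ are at most $L$.

\medskip\noindent\emph{Step 2: a point near which the minors are stable.}
Let $b_0=\lceil\log_p(Cx)\rceil\le L$, with $C$ from Lemma \ref{lem:red}. For $h'\in S_{R+1}$ and $CJ^*<n\le x$ put $\mathbf m_{h'}(n)=p^{b_0}\bl_{h',J^*}(n)\in\cO^R$. Then
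\begin{equation}\label{eq:m}
p^{b_0}c(n-h')\equiv\mathbf m_{h'}(n)\cdot\mathbf x(n)\pmod{p^{J^*}}.
\end{equation}
Let $\phi(n)$ be a minor of the matrix with rows $\mathbf m_{h'}(n)$, and let $J$ be one of the $J_\nu$. There are $O(1)$ such pairs. Let $\phi_J(s)$ be the same minor formed from the rows $p^{b_0}\bl_{h',2J}(s)$. By Lemma \ref{lem:red}, $\phi_J$ has degree $O(J)$ and $\phi(n)\equiv\phi_J(n)\pmod{p^{2J}}$.

Call the integers $n'=n-jh_i$, with $0\le j\le L$ and $1\le i\le R+1$, the neighbours of $n$. Remove from $E^*$ all $n\le\sqrt H$, so that the neighbours of the remaining elements exceed $CJ^*$. For each nonzero $\phi_J$, let $\xi\in\C_p$ run over its zeros and poles with multiplicity, and remove also
\begin{itemize}
\item[(1)] those $n$ with $v(n'-\xi)\ge e'$ for some neighbour $n'$ and some $\xi$;
\item[(2)] those $n$ with $v(n-\xi)\ge e$ for more than $J/(2e')$ of the $\xi$.
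\end{itemize}
Condition (1) removes $O(LJ^*)$ classes modulo $p^{e'}$, and (2) removes $O(e')$ classes modulo $p^e$. In all we remove $O(Hy^{-a-1}\log y)$ elements. So some $n\in E^*$ remains, and we fix it.

Let $n'$ be a neighbour of $n$. As $n'\equiv n\pmod{p^e}$, we have $v(n'-\xi)=v(n-\xi)$ except for at most $J/(2e')$ of the $\xi$, and for those the two valuations differ by at most $e'$. Hence $v(\phi_J(n'))$ and $v(\phi_J(n))$ differ by at most $J/2$. Consequently, for every pair $(\phi,J)$, including those with $\phi_J=0$,
\begin{equation}\label{eq:stable}
\begin{aligned}
v(\phi(n))\le J&\ \Longrightarrow\ v(\phi(n'))\le2J,\\
v(\phi(n))>J&\ \Longrightarrow\ v(\phi(n'))\ge J/2.
\end{aligned}
\end{equation}

\medskip\noindent\emph{Step 3: a long progression.}
For $0\le i\le R+1$ and $1\le m\le R$, consider the least valuation at $n$ of an $m\times m$ minor with rows in $S_i$, taken to be $\infty$ if there is none. These $R(R+2)$ numbers miss some interval $(J_\nu,J_{\nu+1}]$. Put $J=J_\nu$. Let $m_i$ be the largest size of a minor with rows in $S_i$ whose valuation at $n$ is at most $J$, the empty minor being $1$. Since $0\le m_0\le\dots\le m_{R+1}\le R$, there is $i\le R$ with $m_i=m_{i+1}$. Call this number $m$, put $h=h_{i+1}$, and let $\phi$ be an $m\times m$ minor with rows in $S_i$ and $v(\phi(n))\le J$.

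All minors of size $m+1$ with rows in $S_{i+1}$ have valuation greater than $J_{\nu+1}=10LJ$ at $n$. By \eqref{eq:stable}, at each $n'=n-jh$ with $0\le j\le L$ they have valuation at least $5LJ$, while $v(\phi(n'))\le2J$. Let $h'\in S_{i+1}$. Expanding the determinants obtained by bordering $\phi$ with the row $h'$ and any one column, we find
$$\phi(n')\,\mathbf m_{h'}(n')\equiv\sum_{h''\in S_i}\gamma_{h''}\,\mathbf m_{h''}(n')\pmod{p^{5LJ}}$$
with $\gamma_{h''}\in\cO$. Take the scalar product with $\mathbf x(n')$ and use \eqref{eq:m}. Since $S_i+h\subset S_{i+1}$ and $J^*\ge5LJ$, the numbers
$$\beta_j=\min_{h''\in S_i}v\big(p^{b_0}c(n-jh-h'')\big)$$
satisfy $\beta_{j+1}\ge\min(\beta_j,5LJ)-2J$. Also $\beta_0\ge H^{1/3}\ge5LJ$, because $n\in E^*$. Hence $\beta_j\ge3LJ$ for $j\le L$, and in particular
$$v(c(n-jh))\ge L\qquad(0\le j\le L).$$

Let $G$ be the subseries of $F$ on the class of $n$ modulo $h$. Its coefficients are integral, so $w_n(G)\ge\min(1,\sigma)L$. On the other hand $n\ge L\ge h^A$, and Lemma \ref{lem:prog} gives $w_n(G)\le y^{(2a+2)A}+Ay$. For large $H$ these bounds are incompatible. This proves Theorem \ref{thm:local}, and with it Theorem \ref{thm:main}. \qed

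\section{Proof of Theorem \ref{thm:rate}}

Let $f$ have rational coefficients, and write $\lambda_p(f)$ for $\lambda(f)$ at $p$. Lemma \ref{lem:radius}(a) and Theorem \ref{thm:local} show that
$$\rho(f)=\sum_p\lambda_p(f)\log p.$$
If $f$ is not congruence, some $\lambda_p(f)$ is positive by \cite{CDT}. So the first bound follows from the next lemma, which we prove by bounding the denominator of the rational number $\lambda_p(f)/\mu$.

\begin{lemma}\label{lem:index}
If $\lambda_p(f)>0$ and $d=[\SL:\G]$, then $\lambda_p(f)\ge1/(9d)$.
\end{lemma}

\begin{proof}
Write $\mu=p^a\mu'$ with $p\nmid\mu'$, and put $\lambda=\lambda_p(f)/\mu$. The form $\Theta=(\sum_{n\in\Z}q^{n^2})^2$ has weight one for $\G_1(4)$, has no zeros in the upper half plane, and is a unit in $\Z[[q]]$. So $g=f(p^az)/\Theta(z)^k$ is a modular function for a group of index at most $18p^ad$. The series $x=j^{-1/\mu'}=q^{1/\mu'}+\cdots$ has $p$-integral coefficients. Thus $g\in\Q((x))$, with $p$-adic radius of convergence $p^{-\lambda}$.

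Let $X$ be the smooth projective curve over $\Q_p$ with function field $\Q_p(x,g)$. The expansion defines a rational point $O$, which is a simple zero of $x$. Let $B$ be the reduced divisor of zeros and poles of $x$. Outside $B$, the map $x$ is ramified only over the $\mu'$ points where $j=1728$, with indices at most $2$. By the Hurwitz formula,
\begin{equation}\label{eq:deg}
\deg\Omega^1_X(B)\le\tfrac12\mu'\cdot18p^ad=9\mu d.
\end{equation}

The expansion of $g$ gives a section of $x$ over $|x|<p^{-\lambda}$. Its image is an open disc $\mathbb D\ni O$ in the Berkovich curve of $X$ over $\C_p$. The boundary point $\zeta$ of $\mathbb D$ is Galois invariant, and it is of type 2 by Lemma \ref{lem:radius}(c). Let $Y$ be the component of $\{|x|\le p^{-\lambda}\}$ containing $O$. If $Y$ had degree one over the closed disc, the expansion of $g$ would converge at radius $p^{-\lambda}$. This is impossible, by the argument for the first assertion of Lemma \ref{lem:model}. So $Y$ contains a zero $P_0\ne O$ of $x$. Join $P_0$ to $\zeta$ by an arc in $Y$, and continue along an arc on which $|x|$ increases, to a pole $P_1$ of $x$. The resulting arc avoids $\mathbb D$.

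Let $V=H^0(X,\Omega^1_X(B-O))$. For $\omega=\sum_{n\ge1}b_nx^n\,dx/x$ in $V\otimes\C_p$, put $\|\omega\|=\sup|b_n|p^{-\lambda n}$. This is the norm of $\omega$ at $\zeta$. Let $\Res\omega$ be the sum of the residues of $\omega$ along the branches at $\zeta$ on which $|x|$ increases. Then $|\Res\omega|\le\|\omega\|$, and Galois invariance gives $\Res\omega\in\Q_p$ for $\omega\in V$.

Over a finite extension $K$ of $\Q_p$, take a semistable model with smooth components in which $\zeta$ corresponds to a component, $\mathbb D$ is a residue disc, and $P_0,P_1$ reduce to distinct smooth points. Our arc determines a chain of components. On each of them choose a differential with just two simple poles, of residues $1$ and $-1$, at the points where the arc enters and leaves. Take zero on all other components. This defines a section of the dualizing sheaf of the special fibre twisted by $P_0+P_1$. That sheaf has no $H^1$, so the section lifts. The lift $\omega\in V\otimes K$ has $\|\omega\|=1$. It also has $|\Res\omega|=1$, because $|x|$ increases on exactly one of the two branches of the arc at $\zeta$.

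Write $\omega=\sum\epsilon_i\omega_i$, where $\omega_i\in V$ and $(\epsilon_i)$ is an orthogonal basis of $K$ over $\Q_p$. Then $\|\epsilon_i\omega_i\|\le1$ for all $i$, and $|\Res(\epsilon_i\omega_i)|=1$ for some $i$. For this $i$,
$$\|\omega_i\|=|\Res\omega_i|\in p^\Z.$$
Let $n\ge1$ be the first index at which the supremum defining $\|\omega_i\|$ is attained. The coefficients of $\omega_i$ lie in $\Q_p$, so $n\lambda\in\Z$. As a section of $\Omega^1_X(B)$, the differential $\omega_i$ has $n$ zeros in $\mathbb D$, so $n\le9\mu d$ by \eqref{eq:deg}. Hence $\lambda\ge1/(9\mu d)$.
\end{proof}

For the second bound we use Guo's holonomy bound \cite[Theorem 3.1, with \S2.1.1 and \S3.2]{Guo}, which reads as follows. There is an absolute constant $c_0>0$ with this property. Let $N_1\ge4$ be even, and let $g_1,\dots,g_m\in\cM_0$ have rational coefficients and cusp widths dividing $N_1$. Suppose that they are linearly independent over the function field of $X(2)$ over $\Q$, and that their coefficients of exponent at most $X$ have a common denominator $O(e^{c_0X/N_1^2})$. Then $m\ll N_1^3\log N_1$.

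Take $N_1=4N_\G$ and $g=f/\Theta^k$, so that $\lambda_p(g)=\lambda_p(f)$ for all $p$. We may assume $\rho(f)\le c_0/N_1^2$. Consider the field generated by $g$ and the functions of level $N_1$ with rational coefficients. Over the function field of $X(2)$ it has a basis consisting of powers of $g$ times congruence functions with integral coefficients. By Lemma \ref{lem:radius}(a), the coefficients of this basis up to exponent $X$ have a common denominator $O(e^{\rho(f)X})$. So the holonomy bound applies, and $g$ is modular for a subgroup of $\G(N_1)$ of index $d_1\ll N_1^3\log N_1$ in $\SL$. Then $g(N_1z)$ is a noncongruence form for a conjugate subgroup of $\SL$ of the same index. The first bound gives $\rho(f)/N_1\ge(\log2)/(9d_1)$, as required. \qed

\begin{thebibliography}{99}

\bibitem{ASD} A. O. L. Atkin and H. P. F. Swinnerton-Dyer, \emph{Modular forms on noncongruence subgroups}, Proc. Sympos. Pure Math. 19 (1971), 1--25.

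\bibitem{BPR} M. Baker, S. Payne and J. Rabinoff, \emph{On the structure of non-Archimedean analytic curves}, Contemp. Math. 605 (2013), 93--121.

\bibitem{BL} A. Beauville and Y. Laszlo, \emph{Un lemme de descente}, C. R. Acad. Sci. Paris S\'er. I 320 (1995), 335--340.

\bibitem{Ber} V. G. Berkovich, \emph{\'Etale cohomology for non-Archimedean analytic spaces}, Publ. Math. IH\'ES 78 (1993), 5--161.

\bibitem{Bez} J.-P. B\'ezivin, \emph{Une g\'en\'eralisation du th\'eor\`eme de Skolem--Mahler--Lech}, Quart. J. Math. Oxford 40 (1989), 133--138.

\bibitem{BB} Yu. Bilu and A. Borichev, \emph{Remarks on Eisenstein's theorem}, arXiv:1112.2290.

\bibitem{CDT} F. Calegari, V. Dimitrov and Y. Tang, \emph{The unbounded denominators conjecture}, J. Amer. Math. Soc. 38 (2025), 627--702.

\bibitem{Guo} E. Guo, \emph{Quantitativity in the unbounded denominators conjecture}, arXiv:2612.00929.

\bibitem{Ked} K. S. Kedlaya, \emph{Counting points on hyperelliptic curves using Monsky--Washnitzer cohomology}, J. Ramanujan Math. Soc. 16 (2001), 323--338.

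\bibitem{LL} W.-C. W. Li and L. Long, \emph{Fourier coefficients of noncongruence cuspforms}, Bull. London Math. Soc. 44 (2012), 591--598.

\bibitem{Met} C. Methfessel, \emph{On the zeros of recurrence sequences with non-constant coefficients}, Arch. Math. 74 (2000), 201--206.

\bibitem{Ser} J.-P. Serre, \emph{Le probl\`eme des groupes de congruence pour $SL_2$}, Ann. of Math. 92 (1970), 489--527.

\bibitem{Shi} G. Shimura, \emph{Introduction to the arithmetic theory of automorphic functions}, Princeton University Press, 1971.

\bibitem{Stu} J. Sturm, \emph{On the congruence of modular forms}, Lecture Notes in Math. 1240, Springer, 1987, 275--280.

\bibitem{Sze} E. Szemer\'edi, \emph{On sets of integers containing no four elements in arithmetic progression}, Acta Math. Acad. Sci. Hungar. 20 (1969), 89--104.

\end{thebibliography}

\end{document}
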